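\documentclass[11pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Neoclassical diffusion as an averaging limit for a charged particle in a toroidal magnetic field}
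\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Langevin equation for a charged particle in a strong three-dimensional magnetic field whose lines lie on tori, as in a tokamak or a stellarator. No symmetry is assumed, and magnetic axes, separatrices and a dense set of resonant tori are allowed. We prove that, as the Larmor radius $\rho$ tends to zero, the torus occupied by the particle converges on the time scale $\rho^{-2}$ to a diffusion on a graph. The diffusion coefficient is the one predicted by neoclassical transport theory. This holds for every fixed collision frequency. We also treat the Smoluchowski-Kramers regime of diverging collision frequency, where the Pfirsch-Schl\"uter coefficient appears. In both cases we obtain the exact asymptotics of the mean confinement time.
\end{abstract}

\section{Introduction}

The subject of this paper is a charged particle that moves in space under a strong magnetic field and collides with a background in thermal equilibrium,
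\begin{equation}\label{lang}
\ddot q_\rho(t)=\frac1\rho\,\dot q_\rho(t)\times B(q_\rho(t))-\nabla\Phi(q_\rho(t))-\nu\,\dot q_\rho(t)+\sqrt{2\nu}\,\dot w(t).
\end{equation}
Here $\rho$ is the Larmor radius, $\nu$ is the collision frequency and $w$ is a Brownian motion in $\R^3$. The field $B$ is divergence free, has no zeros, and is tangent to the level sets of a function $\psi$. The regular components of these level sets are tori, and the potential $\Phi$ is constant on each of them. We want to know how fast the particle crosses the tori when $\rho$ is small. This is the basic question about collisional losses in magnetic confinement.

\bigskip

If time is measured in units of $1/\rho$, equation \eqref{lang} describes a particle with mass $\mu=\rho^2$ and friction $\e=\nu\rho$. For motion in a plane, the limit $\mu\to0$ followed by $\e\to0$ was studied by Cerrai and Freidlin \cite{cf} for a constant field, and by Cerrai, Wehr and Zhu \cite{cwz} for a field of variable intensity $\lambda$. The key observation of \cite{cwz} is that the noise-induced drift created by the first limit dominates in the second. For a noise of unit strength, the small mass limit has the form
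\[
dq_\e=\frac1{2\e}\,\frac{\nabla^\perp\lambda(q_\e)}{\lambda^2(q_\e)}\,dt+\text{terms of order one}.
\]
The position has no limit, but the averaging principle of Freidlin and Wentzell \cite[Chapter 8]{fw} yields a diffusion on the graph of the level sets of $\lambda$.

We borrow this scheme: isolate the singular drift, average over the fast motion, and look for the limit on a graph. In three dimensions the drift is a multiple of $\curl(B/|B|^2)$, and its role changes. The fastest motion through space is now the streaming along the field lines. The drift crosses the tori, with zero total flux through each of them, and transport comes from its fluctuations.

The physical description of this effect is the {\em neoclassical theory}. It goes back to Kruskal and Kulsrud \cite{kk}, Pfirsch and Schl\"uter \cite{ps}, and Galeev and Sagdeev \cite{gs}; see \cite{hh,hel} for reviews. Write $b=B/|B|$ and split the velocity as $v=v_\parallel b+v_\perp$. By a formal expansion one is led, on each torus, to the {\em drift-kinetic equation} for a function $g(x,v_\parallel,|v|)$,
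\begin{equation}\label{dke}
v_\parallel\, b\cdot\nabla g+\tfrac12|v_\perp|^2(\dv b)\,\partial_{v_\parallel}g+\nu(\Delta_v-v\cdot\nabla_v)g=-v_d\cdot\nabla\psi,
\end{equation}
where
\[
v_d=\frac b{|B|}\times\Big(v_\parallel^2\,(b\cdot\nabla)b+\tfrac12|v_\perp|^2\,\nabla\log|B|\Big).
\]
The prediction is that $\psi(q_\rho)$ diffuses with coefficient $\nu\rho^2D_\nu$, where
\begin{equation}\label{Dnu}
D_\nu=\big\langle |\nabla\psi|^2/|B|^2\big\rangle+\big\langle|\nabla_vg|^2\big\rangle
\end{equation}
and the brackets denote the equilibrium average on the torus. The first term is the classical coefficient. The second is the neoclassical one, and in applications it is much the larger.

As far as we know, this prediction has not been derived rigorously from particle dynamics or from a kinetic equation, even for axisymmetric fields. The available results reach times of order $1/\rho$ and capture the drift. Herda and Rodrigues \cite{hr} treated the Fokker-Planck equation of \eqref{lang} on that time scale for a uniform field. Bostan and Vu \cite{bv} considered curved fields and a self-consistent potential, and Filbet and Rodrigues \cite{fr} studied the collisionless motion. The diffusion is only visible at times of order $1/\rho^2$. In a different direction, Drivas, Ginsberg and Grayer \cite{dgg} averaged over Diophantine tori the anisotropic heat equation
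\[
\dv\big(b\,(b\cdot\nabla u)+\e\,\nabla_\perp u\big)=0.
\]
This equation contains no drift, so its limit has only a coefficient of classical type.

There is also an obstruction to the formal expansion itself. Without symmetry, \eqref{dke} has in general no solution on a torus with closed field lines. If $\psi=z_0$ is such a torus, then
\begin{equation}\label{blow}
D_\nu(z)\geq c\,|z-z_0|^{-2}
\end{equation}
for $z$ near $z_0$, and these tori are typically dense. The difficulty was pointed out by Grad \cite{grad} for equilibria, and by Boozer \cite{boo} for transport. They argued that profiles must flatten at every resonance. Thus the expected coefficient may be integrable on no interval, and smooth test functions cannot identify the limit.

\bigskip

In this paper we prove the neoclassical prediction for \eqref{lang}, resonances included. Let $\Gamma$ be the graph of the connected components of the level sets of $\psi$, and let $\Pi$ be the projection onto $\Gamma$. We assume that almost every torus is Diophantine, which is true when the field has shear. We show in Theorem \ref{main} that, for every $\nu>0$, the process $\Pi(q_\rho(t/\nu\rho^2))$, stopped at the wall, converges weakly to the diffusion on $\Gamma$ with generator
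\[
\frac1{T(z)}\frac d{dz}\Big(T(z)D_\nu(z)\frac d{dz}\Big),\qquad T(z)=\oint\frac{e^{-\Phi}}{|\nabla\psi|}\,dS,
\]
and with Kirchhoff conditions at the separatrices. The rescaled mean exit time converges too, to an explicit integral. The same is true in the Smoluchowski-Kramers regime $\mu\ll\e^2\ll1$, with the Pfirsch-Schl\"uter coefficient $D_\infty$ in place of $D_\nu$. Our bounds on $D_\nu$ also give the orders of magnitude expected for $\nu D_\nu$ at low collisionality: $\nu$ in a tokamak, and $1/\nu$ when trapped particles have a net drift across the tori.

We first solve \eqref{dke}, smoothly in all variables, up to an error that is flat on a given compact set $E$ of Diophantine tori. We then use test functions whose gradient concentrates on $E$ as $\rho\to0$. They do not converge in the domain of the limit generator, but they determine the relation between flux and gradient on $E$. An energy estimate shows that the remaining null set carries no part of the gradient, and it also gives the gluing conditions. Several tools are taken from elsewhere: perturbed test functions \cite{psv}, the smooth truncation of small divisors used in KAM theory \cite{po}, forward and backward martingales \cite{lz}, and the description of averaging on graphs by Dirichlet forms \cite{br}.

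Our results concern a test particle in given fields, with the Langevin collision operator and not the Landau one. The limit $\nu\to0$ is taken only after $\rho\to0$.

\section{Well-posedness of the drift-kinetic problem}

Let $\cO\subset\R^3$ be a bounded domain with smooth connected boundary. We follow the particle only until it leaves $\overline\cO$. We may therefore regard $\overline\cO$ as a subset of a large flat torus $\bT^3$, on which $B$ and $\Phi$ are of class $C^\infty$.

\begin{Hypothesis}\label{H1}
\begin{enumerate}
\item On $\overline\cO$ we have $\dv B=0$ and $B\neq0$.
\item There is $\psi\in C^\infty(\overline\cO)$ such that $B\cdot\nabla\psi=0$ and $\nabla\Phi\times\nabla\psi=0$.
\end{enumerate}
\end{Hypothesis}

The magnetic force does no work, so \eqref{lang} has a unique global solution. The generator of $(q_\rho,\dot q_\rho)$ is
\[
L_\rho=\rho^{-1}\Omega+L_1,\qquad L_1=L_0-\nu N,
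\]
where
\[
\Omega=(v\times B)\cdot\nabla_v,\qquad L_0=v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v,\qquad N=-\Delta_v+v\cdot\nabla_v.
\]
Let $\gamma$ be the standard Gaussian density, and write $\overline g=\int g\gamma\,dv$. The finite measure $m=e^{-\Phi}\gamma\,dx\,dv$ is invariant. In $L^2(m)$ the operators $\Omega$ and $L_0$ are skew-symmetric, and $N$ is symmetric. We have $\overline{gNg}=\overline{|\nabla_vg|^2}$, and $N$ acts as multiplication by $l$ on the Hermite polynomials of degree $l$.

A compact component of a level set of $\psi$ without critical points is a torus, since $B$ is tangent to it and has no zeros. If it lies in $\cO$, it has a neighborhood $U$ with coordinates $(z,\theta)\in I\times\bT^2$ such that
\begin{equation}\label{chart}
z=\psi,\qquad dx=\Lambda\,dz\,d\theta,\qquad B\cdot\nabla=\Lambda^{-1}\,\omega(z)\cdot\partial_\theta.
\end{equation}
We recall why. On each torus $B$ preserves the area form $dS/|\nabla\psi|$, so its contraction with this form is a closed one-form without zeros. By Kolmogorov's theorem \cite{kol,st}, a field without zeros that preserves a smooth area form on a two-torus is, in suitable coordinates, a positive multiple of a constant field. Hence there is a second closed one-form which is positive on $B$, on the given torus and therefore on the nearby ones. The two forms are independent at every point. Their linear combinations with standard periods are $d\theta_1$ and $d\theta_2$.

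We fix such a chart until the end of Section \ref{sec3}, and set
\[
T(z)=\oint_{\psi=z}\frac{e^{-\Phi}}{|\nabla\psi|}\,dS,\qquad
\av g(z)=\frac{\int\overline g\,\Lambda\,d\theta}{\int\Lambda\,d\theta},\qquad \sigma=v\cdot\nabla\psi.
\]
Since $\overline{L_0G}=e^\Phi\dv(e^{-\Phi}\,\overline{vG})$, the divergence theorem gives
\begin{equation}\label{flux}
T\av{L_1G}=T\av{L_0G}=\big(T\av{\sigma G}\big)'.
\end{equation}
Similarly, $\av{\dv Z}=0$ if the vector field $Z$ has the same flux through all the tori.

The torus $z$ is {\em Diophantine} if, for some $\delta>0$,
\[
|k\cdot\omega(z)|\geq\delta\,|k|^{-1/\delta},\qquad k\in\mathbb Z^2\setminus\{0\}.
\]
A compact set $E\subset I$ is {\em admissible} if this holds with the same $\delta$ for all $z\in E$. We fix an admissible set $E$.

Let $\cS$ be the space of functions $g$ on $U\times\R^3$ such that $\gamma^{1/2}g$ is a smooth function of $x$ with values in the Schwartz space. Equivalently, all the functions $N^k\partial_x^\alpha g$ are locally bounded in $x$ with values in $L^2(\gamma)$. We call $g\in\cS$ {\em flat}, and write $g\equiv0$, if it vanishes with all its derivatives for $z\in E$. By Taylor's formula, every seminorm of a flat function is $O(\mathrm{dist}(z,E)^j)$ for every $j$.

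Let $P$ be the average over the rotations of $v$ around $b(x)$. A function is {\em gyrotropic} if $Pg=g$. Up to the factor $-|B|$, the operator $\Omega$ generates these rotations. Hence it has an inverse $\Omega^{-1}$ on the kernel of $P$, given by a weighted integral over the rotations. The space $\cS$ and the relation $\equiv$ are preserved by $P$, by $\Omega^{-1}$, and by differential operators whose coefficients are smooth in $x$ and polynomial in $v$. We shall often use
\begin{equation}\label{Pvv}
Pv=v_\parallel b,\qquad P(v\otimes v)=v_\parallel^2\,b\otimes b+\tfrac12|v_\perp|^2(I-b\otimes b).
\end{equation}

For gyrotropic $g$ we define $\cK g=PL_1g$. By \eqref{Pvv} and $b\cdot\nabla\Phi=0$, this is the left hand side of \eqref{dke}. Let $p=(p_1,p_2,p_3)$ be the components of $v$ in the orthonormal frame $(\nabla\psi/|\nabla\psi|,\ b\times\nabla\psi/|\nabla\psi|,\ b)$. In the variables $(x,p)$,
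\[
\cK=p_3\,b\cdot\nabla+(\dv b)\,\cM-\nu N,\qquad
\cM=\tfrac12(p_1^2+p_2^2)\,\partial_{p_3}-\tfrac12p_3\,(p_1\partial_{p_1}+p_2\partial_{p_2}).
\]
The vector field $\cM$ preserves $|p|$ and has divergence $-p_3$. Thus $\cM-p_3/2$ is skew-symmetric in $L^2(\gamma)$, and $\overline{\cM g}=\overline{p_3g}$. As $\dv b=-b\cdot\nabla\log|B|$, we get
\begin{equation}\label{conj}
\cT h:=\Lambda|B|^{1/2}\,\cK\big(|B|^{1/2}h\big)=p_3\,\omega(z)\cdot\partial_\theta h+\beta\,(\cM-p_3/2)h-\nu\Lambda|B|\,Nh,
\end{equation}
with $\beta=\Lambda|B|\dv b$. The first two terms of $\cT$ are skew-symmetric in $L^2(\gamma\,d\theta\,dp)$. Hence $\cK+\nu N$ is skew-symmetric for $\av\cdot$ on each torus, and
\begin{equation}\label{Kid}
\av{g\,\cK g}=-\nu\av{|\nabla_vg|^2},\qquad \overline{\cK g}=B\cdot\nabla\big(\overline{v_\parallel g}/|B|\big).
\end{equation}

The operator $\cK$ has no smoothing effect across the field lines and no spectral gap. We invert it in two steps. The first step contains all the small divisors.

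\begin{Lemma}\label{mde}
For every $r\in C^\infty(U)$ there is $n\in C^\infty(U)$ such that $B\cdot\nabla n\equiv r-\av r$.
\end{Lemma}

\begin{proof}
Let $r_k(z)$ be the Fourier coefficients of $\Lambda(r-\av r)$, so that $r_0=0$. Take a smooth even function $\zeta$ which vanishes near $0$ and equals $1$ outside $(-1/2,1/2)$, and put
\[
n=\sum_{k\neq0}\frac{\zeta\big(\delta^{-1}|k|^{1/\delta}\,k\cdot\omega(z)\big)}{i\,k\cdot\omega(z)}\,r_k(z)\,e^{ik\cdot\theta}.
\]
Each derivative of the fraction grows polynomially in $k$, while each derivative of $r_k$ decays faster than any power. So the series converges in $C^\infty(U)$. The same holds for the series of $B\cdot\nabla n-r+\av r$, and each of its terms vanishes near $E$.
\end{proof}

Let $Q$ be the projection onto the Hermite components of degree at least two.

\begin{Lemma}\label{high}
For every gyrotropic $r\in\cS$ there is a gyrotropic $g\in\cS$ with $Qg=g$ and $Q\cK g=Qr$.
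\end{Lemma}

\begin{proof}
By \eqref{conj} it is enough to solve $Q\cT h=Qr$ with $Qh=h$, for an arbitrary gyrotropic $r\in\cS$. Let $Q_K$ be the projection onto the gyrotropic functions with Fourier modes of size at most $K$ and Hermite degrees between $2$ and $K$. It commutes with $\partial_z$, $\partial_\theta$ and $N$. On its range, $Q_K\cT$ has a negative definite symmetric part. Hence the problem $Q_K\cT h=Q_Kr$, $Q_Kh=h$, has a unique solution, which is smooth in $z$.

For a multi-index $\alpha$ in $(z,\theta)$, let $\|h\|_{\alpha,k}$ be the norm of $N^{k/2}\partial^\alpha h$ in $L^2(\gamma\,d\theta\,dp)$. It is non-decreasing in $k$. We shall bound
\[
Z_l=\max\{\|h\|_{\alpha,k}\ :\ k\geq1,\ |\alpha|+k\leq l\},\qquad Z_0=0,
\]
uniformly in $K$ and locally uniformly in $z$. The lemma then follows by compactness.

A polynomial $A$ of degree $d$ in $p$ and $\partial_p$ changes the Hermite degree by at most $d$, and has norm $O(j^{d/2})$ in degree $j$. Therefore, for $h_1,h_2$ in the range of $Q$,
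\begin{equation}\label{herm}
|(Ah_1,N^kh_2)|\leq C\,\|N^{i_1/2}h_1\|\,\|N^{i_2/2}h_2\|\qquad\text{if } i_1+i_2\geq2k+d.
\end{equation}
The same bound holds for $([N^k,A]h_1,h_2)$ if $i_1+i_2\geq2k+d-2$.

Fix $l\geq1$. For $|\alpha|<l$ put $k=l-|\alpha|-1$ and $x_\alpha=\|h\|_{\alpha,k+1}$, so that $Z_l=\max x_\alpha$. Write $\alpha'\prec\alpha$ if $|\alpha'|<|\alpha|$, or if $|\alpha'|=|\alpha|$ and $\alpha'$ has fewer derivatives in $z$. We apply $\partial^\alpha$ to the equation and take the scalar product with $N^k\partial^\alpha h$.

Consider first the terms in which no derivative falls on a coefficient. The last term of $\cT$ contributes at most $-c\,x_\alpha^2$. Each of the two skew-symmetric terms $A$ contributes $\frac12([N^k,A]\partial^\alpha h,\partial^\alpha h)$. This vanishes if $k=0$. If $k\geq1$, the commutator bound with $d=1$ and $d=3$ shows that it is at most
\[
C\,\|h\|_{\alpha,k}\Big(\max_{|\alpha'|=|\alpha|+1}\|h\|_{\alpha',k}+\|h\|_{\alpha,k+1}\Big)\leq C\,Z_{l-1}Z_l.
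\]

For the other terms we use \eqref{herm}. When derivatives fall on $\beta$ or on $\Lambda|B|$, we get at most $Cx_\alpha\|h\|_{\alpha',k+2}$ with $|\alpha'|<|\alpha|$. When they fall on $\omega(z)$, we get at most $Cx_\alpha\|h\|_{\alpha',k}$ with $\alpha'\prec\alpha$. In both cases the last factor is at most $x_{\alpha'}$. The source contributes at most $Cx_\alpha$. Altogether,
\[
x_\alpha^2\leq C\,Z_{l-1}Z_l+C\,x_\alpha\Big(1+\max_{\alpha'\prec\alpha}x_{\alpha'}\Big).
\]
Induction along $\prec$ gives $Z_l\leq C(1+\sqrt{Z_{l-1}Z_l})$. Hence $Z_l\leq C(1+Z_{l-1})$, and we conclude by induction on $l$.
\end{proof}

\begin{Theorem}\label{solve}
Under Hypothesis \ref{H1}, for every $\nu>0$ and every gyrotropic $r\in\cS$ there is a gyrotropic $g\in\cS$ such that
\[
\cK g\equiv r-\av r.
\]
On each torus $z\in E$ the solution is unique up to an additive constant.
\end{Theorem}

\begin{proof}
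We may assume $\av r=0$. Given $n\in C^\infty(U)$, Lemma \ref{high} provides $h=Qh$ such that $g=n|B|v_\parallel+h$ satisfies $Q(\cK g-r)=0$. The gyrotropic Hermite polynomials of degree one are the multiples of $v_\parallel$. Thus, by \eqref{Kid},
\[
\cK g-r=(B\cdot\nabla n-\overline r)+e\,v_\parallel
\]
for some $e\in C^\infty(U)$. Choosing $n$ by Lemma \ref{mde}, we obtain $g_1$ with $\cK g_1\equiv r+e_1v_\parallel$.

The same construction with $r=0$ and $n=1$ gives $g_0$ with $\cK g_0=e_0v_\parallel$ and $\overline{v_\parallel g_0}=|B|$. Then
\[
\av{|B|e_0}=\av{g_0\,\cK g_0}=-\nu\av{|\nabla_vg_0|^2}<0.
\]
So there is a smooth function $c(z)$ with $\av{|B|(e_1+ce_0)}=0$. By Lemma \ref{mde} there is $n_1$ with $B\cdot\nabla n_1\equiv-|B|(e_1+ce_0)$. Since $\cK n_1=v_\parallel\,b\cdot\nabla n_1$, the function $g_1+cg_0+n_1$ is a solution.

If $\cK g=0$ on a torus $z\in E$, then $g$ does not depend on $v$, by \eqref{Kid}. Hence $\omega\cdot\partial_\theta g=0$ and $g$ is constant.
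\end{proof}

We now identify the source in \eqref{dke}. Put
\[
J_\perp=\frac{B\times\nabla\psi}{|B|^2},\qquad\chi=v\cdot J_\perp,\qquad s=PL_1\chi.
\]
Then $J_\perp\times B=\nabla\psi$, $P\chi=0$ and $\Omega\chi=-\sigma$. For a field $Z$ tangent to the tori, \eqref{Pvv} gives
\begin{equation}\label{PZ}
PL_1(v\cdot Z)=H_2\;b\cdot(b\cdot\nabla)Z+\tfrac12|v_\perp|^2\dv Z-\nu\,(Z\cdot b)\,v_\parallel,\qquad H_2=v_\parallel^2-\tfrac12|v_\perp|^2.
\end{equation}
Moreover,
\[
b\cdot(b\cdot\nabla)J_\perp=\nabla\psi\cdot\frac{b\times(b\cdot\nabla)b}{|B|},\qquad
\dv J_\perp=\nabla\psi\cdot\frac{b\times\big((b\cdot\nabla)b+\nabla\log|B|\big)}{|B|}.
\]
Hence $s=v_d\cdot\nabla\psi$. Its Gaussian average $\overline s=\dv J_\perp=\nabla\psi\cdot\curl(B/|B|^2)$ is the transversal part of the noise-induced drift, and $\av s=0$.

From now on, $g$ denotes a solution of $\cK g\equiv-s$. By Lemma \ref{mde} we can also choose a smooth field $J=J_\perp+nB$, the Pfirsch-Schl\"uter current, such that
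\begin{equation}\label{J}
J\times B=\nabla\psi,\qquad\dv J\equiv0,\qquad\av{J\cdot B}=0.
\end{equation}
For $z\in E$ we define $D_\nu$ by \eqref{Dnu} and $D_\infty=\av{|J|^2}$. By uniqueness, these numbers depend neither on $E$ nor on the chart. They are therefore defined and finite on every Diophantine torus, and continuous on each admissible set.

The following bounds are in the spirit of the variational principles of neoclassical theory \cite{hh}.

\begin{Lemma}\label{bounds}
On every Diophantine torus, for all $\nu>0$ and $c\in\R$, with $J_c=J+cB$,
\begin{equation}\label{sandwich}
D_\infty\leq D_\nu\leq\av{|J_c|^2}+\frac3{2\nu^2}\big\langle(J_c\cdot\nabla\log|B|)^2\big\rangle.
\end{equation}
\end{Lemma}

\begin{proof}
Taking the curl of $J_c\times B=\nabla\psi$ we get $(B\cdot\nabla)J_c=(J_c\cdot\nabla)B$ on the torus. Hence $b\cdot(b\cdot\nabla)J_c=J_c\cdot\nabla\log|B|=:\ell$. With $h=(J_c\cdot b)v_\parallel$, we have $v\cdot J_c=\chi+h$, and \eqref{PZ} gives
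\[
\cK(g-h)=\nu h-\ell H_2.
\]
The right hand side has zero Gaussian average. By \eqref{Kid}, $\overline{v_\parallel g}=J\cdot b+c'|B|$ for a constant $c'$. Therefore
\[
\av{|\nabla_vg|^2}\geq\av{(J\cdot b+c'|B|)^2}\geq\av{(J\cdot b)^2},
\]
which is the lower bound.

Now multiply the equation by $g-h$. Since $Nh=h$ and $NH_2=2H_2$, we find
\[
\av{|\nabla_vg|^2}=\big\langle\nabla_vg\cdot\nabla_v\big(h+\ell H_2/(2\nu)\big)\big\rangle.
\]
The upper bound follows from the Cauchy-Schwarz inequality and $\overline{|\nabla_vH_2|^2}=6$.
\end{proof}

\begin{Remark}\label{regimes}
\begin{enumerate}
\item Taking $c=0$ gives $D_\nu=D_\infty+O(\nu^{-2})$.
\item A torus is called quasisymmetric if $J_c\cdot\nabla|B|=0$ for some $c$. This is the case when $B$ and $\psi$ are axisymmetric, since one of the fields $J_c$ is then a multiple of the generator of the rotations. On such a torus $\nu D_\nu$ is comparable to $\nu$ for all $\nu>0$.
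\item Suppose that the vector field $\cK+\nu N$ has an orbit bouncing between two points where $b\cdot\nabla|B|\neq0$, and that $s$ has non-zero time average along it. The nearby orbits are periodic. A bump function on a transversal therefore extends to a smooth compactly supported function $\phi$ with $(\cK+\nu N)\phi=0$ and $\av{\phi s}\neq0$. From $\av{\phi s}=\nu\av{\nabla_v\phi\cdot\nabla_vg}$ we get $D_\nu\geq c\,\nu^{-2}$. By \eqref{sandwich}, $\nu D_\nu$ is then comparable to $1/\nu$ for $\nu\leq1$.
\item Suppose that $k\cdot\omega(z_0)=0$ and that the $k$-th Fourier coefficient of $\Lambda\dv J_\perp$ does not vanish at $z_0$. On Diophantine tori $\omega\cdot\partial_\theta n=-\Lambda\dv J_\perp$. So for $z$ near $z_0$ the $k$-th coefficient of $n$ has modulus at least $c/|z-z_0|$. This proves \eqref{blow} for every $\nu\in(0,\infty]$.
\end{enumerate}
\end{Remark}

\section{The guiding-center approximation for the flux function}\label{sec3}

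We let $\rho\to0$ in one of two ways.

\begin{Hypothesis}\label{H2}
Either {\rm(a)} $\nu>0$ is fixed, or {\rm(b)} $\nu\to\infty$ and $\nu\rho\to0$. We write $D=D_\nu$ in case {\rm(a)} and $D=D_\infty$ in case {\rm(b)}.
\end{Hypothesis}

In both cases $\e:=\nu\rho\to0$ and $\rho\leq C\e$. The accelerated process
\[
X_\rho(t)=(x_\rho(t),v_\rho(t))=(q_\rho,\dot q_\rho)\big(t/(\nu\rho^2)\big)
\]
has generator $\cA_\rho=(\nu\rho^2)^{-1}L_\rho$. Its formal adjoint $\cA_\rho^*$ in $L^2(m)$ is obtained by changing the signs of $\Omega$ and $L_0$.

Let $\eta=\e^{1/4}$. Let $f=f_\rho(z)$ be a primitive of the convolution of ${\bf1}_E$ with a smooth mollifier of width $\eta$. For $j\geq1$, the derivative $f^{(j)}$ is $O(\eta^{1-j})$ and is supported within distance $\eta$ of $E$. On this support, flat functions are smaller than every power of $\e$.

We correct $f(\psi)$ in two ways. The first is a polynomial in $v$.

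\begin{Lemma}\label{poly}
Let
\[
F_\rho=f+\rho f'\,v\cdot J+\rho^2F_2,\qquad F_2=\tfrac12f''\big((v\cdot J)^2-|J|^2\big).
\]
Then
\[
\cA_\rho F_\rho=\e^{-1}f'\dv J+\rho^{-1}R_\rho,\qquad \cA^*_\rho F_\rho=-\e^{-1}f'\dv J+\rho^{-1}R^*_\rho.
\]
Here $\e^{-1}f'\dv J\to0$ uniformly, and $R_\rho$, $R_\rho^*$ are polynomials of degree at most three in $v$, with zero Gaussian average and uniformly bounded coefficients. In case {\rm(b)}, the coefficients of $R^*_\rho+f'\,v\cdot J$ tend to zero uniformly.
\end{Lemma}

\begin{proof}
By \eqref{J}, $\Omega(v\cdot J)=-\sigma$ and $\Omega F_2=-f''\sigma\,v\cdot J$. Also $J\cdot\nabla\Phi=0$. Hence
\[
L_\rho F_\rho=\rho f'\big(v\otimes v:\nabla J-\nu\,v\cdot J\big)+\rho^2\big(v\cdot\nabla_xF_2-2\nu F_2\big).
\]
This is the first formula, with
\[
R_\rho=-f'\,v\cdot J-2\rho F_2+\nu^{-1}\big[f'(v\otimes v-I):\nabla J+\rho\,v\cdot\nabla_xF_2\big].
\]
For $R^*_\rho$ the square bracket changes sign. The remaining assertions hold because $\dv J$ is flat and $\rho\eta^{-2}\to0$.
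\end{proof}

When $\nu$ is fixed the square bracket does not disappear, and the drift-kinetic equation is needed. Put $G=\chi+g$ and $\widetilde D=\av{|\nabla_vG|^2}$. The function $\widetilde D$ is smooth on $I$. It equals $D_\nu$ on $E$, because $\av{\chi Ng}=0$.

\begin{Theorem}\label{test}
Assume Hypothesis \ref{H1} and let $\nu$ be fixed. There are functions $\widetilde F_\rho\in\cS$, equal to $f$ outside the support of $f'$, such that in $L^2(m)$
\[
\widetilde F_\rho-f\longrightarrow0,\qquad\cA_\rho^*\widetilde F_\rho-T^{-1}\big(T\widetilde Df'\big)'\longrightarrow0.
\]
\end{Theorem}

\begin{proof}
The reflection $v\mapsto-v$ turns the adjoint of $L_\rho$ into $L_{-\rho}$. So it is enough to give a construction for $L_\rho$ that does not depend on the sign of $\rho$. We look for
\[
\widetilde F_\rho=f+\rho f'G+\rho^2(f'G_1+f''G_2)+\rho^3F_3,
\]
with $G_1,G_2\in\cS$ independent of $\rho$. Note that $L_1(f^{(j)}h)=f^{(j)}L_1h+f^{(j+1)}\sigma h$. Since $\Omega G=-\sigma$, the terms of order one cancel, and
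\begin{align*}
L_\rho\widetilde F_\rho={}&\rho\,\big[f'(L_1G+\Omega G_1)+f''(\sigma G+\Omega G_2)\big]+\rho^2\,[\Psi+\Omega F_3]+\rho^3L_1F_3,\\
\Psi:={}&f'L_1G_1+f''(\sigma G_1+L_1G_2)+f'''\sigma G_2.
\end{align*}

We have $PL_1G=s+\cK g\equiv0$. Moreover,
\begin{equation}\label{cancel}
P(\sigma G)=-\tfrac12P\Omega(G^2)=0,\qquad P(\sigma G^2)=-\tfrac13P\Omega(G^3)=0.
\end{equation}
We may thus take
\[
G_1=-\Omega^{-1}(I-P)L_1G+g_1,\qquad G_2=-\Omega^{-1}(\sigma G)+g_2,
\]
with $g_1,g_2$ gyrotropic. The first square bracket is then $f'$ times a flat function. By Theorem \ref{solve} we choose $g_1$, and then $g_2$, so that
\[
PL_1G_1\equiv\av{L_1G_1},\qquad P(\sigma G_1+L_1G_2)\equiv\av{\sigma G_1+L_1G_2}.
\]

It remains to compute $P\Psi$. Integration by parts in the angle of rotation gives
\[
P(\sigma G_2)=P(G\,\Omega G_2)=-P(\sigma G^2)=0.
\]
In particular $\av{L_1G_2}=0$, by \eqref{flux}. In the same way,
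\[
\av{\sigma G_1}=\av{G\,\Omega G_1}\equiv-\av{G\,L_1G}=\nu\widetilde D-\tfrac12\av{L_0(G^2)}=\nu\widetilde D.
\]
In the last step we used \eqref{cancel} and applied \eqref{flux} to $G^2$, which is allowed since $\gamma G^2$ is a Schwartz function of $v$. By \eqref{flux} again, $\av{L_1G_1}\equiv\nu T^{-1}(T\widetilde D)'$. Hence
\[
P\Psi-\nu\,T^{-1}\big(T\widetilde Df'\big)'
\]
is a combination of $f'$ and $f''$ with fixed flat coefficients.

Finally, let $F_3=-\Omega^{-1}(I-P)\Psi$. This is a combination of $f'$, $f''$ and $f'''$ with fixed coefficients in $\cS$, so that $L_1F_3=O(\eta^{-3})$. After division by $\nu\rho^2$, the flat terms are still smaller than every power of $|\rho|$, and the last term is $O(|\rho|\,\eta^{-3})=O(|\rho|^{1/4})$.
\end{proof}

\section{The averaging limit}

We now pass from a single chart to the whole domain, and determine the limit of the slow component of $X_\rho$.

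\subsection{The graph and further assumptions}

\begin{Hypothesis}\label{H3}
\begin{enumerate}
\item The function $\psi$ is constant on $\partial\cO$ and has no critical points there.
\item The critical set of $\psi$ is a finite union of disjoint smooth closed curves, and the Hessian of $\psi$ is non-degenerate in the directions normal to them.
\item Almost every point of $\cO$ lies on a Diophantine torus.
\end{enumerate}
\end{Hypothesis}

\begin{Remark}
The last condition holds if the direction of $\omega(z)$, that is the rotational transform, has non-zero derivative for almost every $z$. The conditions on $(B,\psi)$ are preserved by volume-preserving diffeomorphisms, so they impose no symmetry.
\end{Remark}

Let $\Gamma$ be the space of the connected components of the level sets of $\psi$, and let $\Pi:\overline\cO\to\Gamma$ be the projection. It is a finite graph. Since every torus separates $\cO$, it is a tree. Its exterior vertices are the wall $O_*=\Pi(\partial\cO)$ and the curves of local extrema of $\psi$, which are the magnetic axes. Its interior vertices are the components that contain curves of saddle points. On each edge we use the coordinate $z=\psi$, and $dz$ denotes the corresponding length measure on $\Gamma$.

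For $y$ inside an edge, let $\cO(y)$ be the region enclosed by the torus $\Pi^{-1}(y)$. We define
\[
V(y)=\int_{\cO(y)}e^{-\Phi}\,dx,\qquad a(y)=T(y)D(y).
\]
The function $a$ is finite almost everywhere, and
\begin{equation}\label{alow}
a(y)\geq\oint_{\Pi^{-1}(y)}\frac{e^{-\Phi}|\nabla\psi|}{|B|^2}\,dS\geq c\,V(y).
\end{equation}
Indeed, the integral is bounded below away from the axes. Near an axis, $\oint|\nabla\psi|\,dS=|\int_{\cO(y)}\Delta\psi\,dx|$ and $\Delta\psi\neq0$. There $V(y)$ is comparable to the distance in $\Gamma$ from $y$ to the axis.

We identify a function $h$ on $\Gamma$ with $h\circ\Pi$, extended by zero outside $\overline\cO$. By the coarea formula this embeds $L^2(\Gamma,T\,dz)$ isometrically in $L^2(m)$.

\begin{Definition}\label{form}
Let $\mathcal D$ be the set of functions $u$ on $\Gamma$ that are locally absolutely continuous inside the edges, are continuous at the interior vertices, tend to zero at $O_*$, and satisfy
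\[
\cE(u,u):=\int_\Gamma a\,|u'|^2\,dz<\infty.
\]
We denote by $Y$ the diffusion associated with the form $(\cE,\mathcal D)$ in $L^2(\Gamma,T\,dz)$, and by $\tau$ its lifetime. For $t\geq\tau$ we put $Y(t)=O_*$.
\end{Definition}

Let us check that $Y$ is well defined. A function $u\in\mathcal D$ is recovered by integrating $u'$ along the path $[y,O_*]$, so $u\mapsto u'$ maps $\mathcal D$ isometrically onto $L^2(\Gamma,a\,dz)$. By \eqref{alow},
\[
|u(y)|^2\leq C\,\cE(u,u)\int_{[y,O_*]}\frac{dz}V,
\]
and the integral grows only logarithmically at the axes. Hence $\mathcal D$ embeds in $L^2(\Gamma,T\,dz)$ and the form is closed. Consider the functions whose derivative is bounded and supported in finitely many admissible sets. By Hypothesis \ref{H3}, they are dense both in $\mathcal D$ and in $C_0(\Gamma\setminus\{O_*\})$. Thus $\cE$ is a strongly local regular Dirichlet form on $\Gamma\setminus\{O_*\}$. Every such form is associated with a Markov process with continuous paths and no killing inside the state space \cite[Sections 4.5 and 7.2]{fot}.

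The generator of $Y$ is $T^{-1}(au')'$. At an interior vertex, the fluxes $au'$ along the adjacent edges, oriented away from the vertex, add up to zero. We shall use these conditions in an integrated form. For a bounded function $h$ on $\Gamma$, let
\[
j_h(y)=\pm\int_{\cO(y)}h\,e^{-\Phi}\,dx,
\]
with the sign $+$ if $\psi$ increases outwards. We have $x\in\cO(y)$ exactly when $y$ lies between $\Pi(x)$ and $O_*$. Hence, by \eqref{alow} and Fubini's theorem,
\begin{equation}\label{fub}
\int_\Gamma h\,\phi\,T\,dz=-\int_\Gamma j_h\,\phi'\,dz,\qquad\phi\in\mathcal D.
\end{equation}

For an admissible set $E$ in any chart, let $f_E\in\mathcal D$ be the function with derivative ${\bf1}_E$. We normalize the function $f=f_\rho$ of Section \ref{sec3} in the same way: it is locally constant outside the chart and vanishes near $O_*$. Then $f\in C_c^\infty(\cO)$ and $f\to f_E$ uniformly. The functions $F_\rho$ and $\widetilde F_\rho$ are extended by $f$ outside the chart.

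\subsection{The limit of $\Pi(x_\rho)$}

Let $\tau_\rho$ be the exit time of $x_\rho$ from $\overline\cO$. To avoid kinetic boundary conditions, we approximate the wall by a killing rate. Take a smooth $\kappa\geq0$ on $\bT^3$ that vanishes exactly on $\overline\cO$. For $\lambda\in(0,1]$, $M\geq1$ and $\varphi\in L^2(m)$ vanishing for $x\notin\overline\cO$, set
\begin{equation}\label{res}
u(x,v)=\E_{x,v}\int_0^\infty\exp\Big(-\lambda t-M\int_0^t\kappa(x_\rho(t'))\,dt'\Big)\,\varphi(X_\rho(t))\,dt.
\end{equation}
The limit $M=\infty$ gives the resolvent of the process killed at $\tau_\rho$. We write
\[
u=n+\rho h,\qquad n=\overline u,\qquad W=\overline{vh},\qquad K=\overline{v\otimes v\,h}.
\]
All norms below are $L^2$ norms. Clearly $\|W\|+\|K\|\leq C\|h\|$.

\begin{Lemma}\label{energy}
Let $1\leq M\leq1/\rho$ or $M=\infty$. With $C$ independent of $\rho$, $\lambda$ and $M$, we have $\|u\|+\|h\|\leq C\|\varphi\|$. For finite $M$ we also have $M\int\kappa u^2\,dm\leq C\|\varphi\|^2$. Moreover,
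\begin{equation}\label{mom}
\nabla n=W\times B-\rho\dv K+\e\,\Xi,\qquad\|\Xi\|\leq C\|\varphi\|.
\end{equation}
This identity holds on $\bT^3$ if $M$ is finite, and on $\cO$ if $M=\infty$. In both cases,
\begin{equation}\label{cont}
\dv(e^{-\Phi}W)=\e\,e^{-\Phi}(\lambda n-\overline\varphi)\qquad\text{on }\cO.
\end{equation}
\end{Lemma}

\begin{proof}
Let $M$ be finite. By density we may take $\varphi$ smooth with compact support. Then $u$ is a bounded solution of $(\lambda+M\kappa-\cA_\rho)u=\varphi$, and it is smooth by H\"ormander's theorem. We multiply by $u$ times the square of a cutoff in $|v|$, integrate, and remove the cutoff. The Gaussian Poincar\'e inequality gives $\|h\|\leq\rho^{-1}\|\nabla_vu\|$, so that
\begin{equation}\label{en}
\lambda\|u\|^2+M\int\kappa u^2\,dm+\|h\|^2\leq\|\varphi\|\,\|u\|.
\end{equation}

Integrating the equation against $\gamma$ gives \eqref{cont}. Integrating it against $v\gamma$ gives the identity in \eqref{mom}, with
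\[
\Xi=W+\nu^{-1}K\nabla\Phi+\rho^2(\lambda+M\kappa)W-\rho\,\overline{v\varphi}.
\]
For $M\leq1/\rho$ we get $\|\Xi\|\leq C(\|h\|+\|\varphi\|)$.

If $\nabla n=H-\rho\dv K$ on $\bT^3$, put $n_2=-\rho\,\Delta^{-1}\dv\dv K$ and $n_1=n-n_2$. Then $\Delta n_1=\dv H$, and hence
\begin{equation}\label{split}
n=n_1+n_2,\qquad\|\nabla n_1\|\leq C\|H\|,\qquad\|n_2\|\leq C\rho\,\|K\|.
\end{equation}
We combine this with the Poincar\'e inequality $\|n_1\|^2\leq C(\|\nabla n_1\|^2+\int\kappa n_1^2\,dx)$ and with \eqref{en}. The result is $\|u\|^2\leq C(\|\varphi\|\|u\|+\|\varphi\|^2)$, which proves the lemma for $M\leq1/\rho$.

For $\varphi\geq0$ the function $u$ decreases with $M$, so $\|u\|\leq C\|\varphi\|$ for all $M$ and $\varphi$. Then \eqref{en} bounds $h$ for all $M$. We let $M\to\infty$ and recall that $\kappa=0$ on $\cO$.
\end{proof}

\begin{Lemma}\label{resolvent}
Let $\varphi$ be a bounded function on $\Gamma$, and let $u_\rho$ be given by \eqref{res} with $\lambda=1$ and $M=\infty$. Then $u_\rho$ converges in $L^2(m)$ to the unique $u\in\mathcal D$ such that
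\begin{equation}\label{weak}
\cE(u,\phi)+\int_\Gamma(u-\varphi)\,\phi\,T\,dz=0,\qquad\phi\in\mathcal D.
\end{equation}
\end{Lemma}

\begin{proof}
We may assume $\varphi\geq0$ and argue along subsequences.

{\em Step 1. Compactness.} Let $\hat u_\rho$ correspond to $M=1/\rho$, so that $0\leq u_\rho\leq\hat u_\rho\leq\sup\varphi$. By Lemma \ref{energy} and \eqref{split}, $\hat u_\rho$ converges in $L^2$ to some $\hat u\in H^1(\bT^3)$ that vanishes outside $\cO$.

We also apply \eqref{split} to $\zeta n_\rho$, with $\zeta\in C_c^\infty(\cO)$. Since $u_\rho$ is bounded, it follows that $u_\rho$ and $n_\rho$ converge in $L^2$ to a function $u(x)$. We may assume that $W_\rho\to W$ weakly. From \eqref{mom} and \eqref{cont},
\begin{equation}\label{mhs}
\nabla u=W\times B,\qquad\dv(e^{-\Phi}W)=0\qquad\text{on }\cO.
\end{equation}
Thus $u\in H^1(\cO)$. Its trace on $\partial\cO$ is zero, because $0\leq u\leq\hat u$.

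{\em Step 2. The limit is a function on $\Gamma$.} By \eqref{mhs}, $B\cdot\nabla u=0$. In a chart this reads $(k\cdot\omega(z))\,u_k(z)=0$ for the Fourier coefficients of $u$. By Hypothesis \ref{H3}, $u$ depends only on $z$. It is therefore a locally absolutely continuous function inside the edges, and it tends to zero at $O_*$.

Let $\mathcal C$ be the level component corresponding to an interior vertex. Around a regular point of $\mathcal C$, take a small coordinate cube having $\psi$ as one coordinate. Each of its two halves is mapped into a single edge, so on the cube $u$ is an $H^1$ function of $\psi$ alone. The limits of $u$ along these two edges are therefore equal. Their common value is locally constant on the regular part of $\mathcal C$. Near a saddle point, $\mathcal C$ consists of four sheets. Consecutive sheets bound the same sector, and so carry the same value. Since $\mathcal C$ is connected, $u$ is continuous at the vertex.

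{\em Step 3. The flux.} We claim that
\begin{equation}\label{law}
\int_Ej_{u-\varphi}\,dz=\int_Ea\,u'\,dz
\end{equation}
for every admissible set $E$. Let $F=\widetilde F_\rho$ in case (a), and $F=F_\rho$ in case (b). The equation $u_\rho-\cA_\rho u_\rho=\varphi$ holds on $\cO\times\R^3$ in the sense of distributions. The function $F$ has compact support in $x\in\cO$, and a cutoff in $v$ shows that it may be used as a test function. Since $F\to f_E$ in $L^2(m)$, \eqref{fub} gives
\begin{equation}\label{pair}
\int u_\rho\,\cA_\rho^*F\,dm=\int(u_\rho-\varphi)F\,dm\longrightarrow-\int_Ej_{u-\varphi}\,dz.
\end{equation}

In case (a), put $r=T\widetilde Df'$ and $Z=e^{-\Phi}T^{-1}\nabla\psi/|\nabla\psi|^2$. Then $e^{-\Phi}T^{-1}r'=\dv(rZ)-r\dv Z$. By Theorem \ref{test} and \eqref{mom}, the left hand side of \eqref{pair} equals
\[
-\int rZ\cdot(W_\rho\times B)\,dx-\rho\int K_\rho:\nabla(rZ)\,dx-\int n_\rho\,r\dv Z\,dx+o(1).
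\]
Here $r\to a{\bf1}_E$ strongly in $L^2$, and $\rho\,\|\nabla(rZ)\|=O(\rho/\eta)\to0$. The flux of $Z$ through each torus is $1$, so $\av{\dv Z}=0$ and the third integral tends to zero. By \eqref{mhs}, the first term tends to $-\int a{\bf1}_E\,Z\cdot\nabla u\,dx=-\int_Eau'\,dz$.

In case (b), Lemma \ref{poly} shows that the left hand side of \eqref{pair} is
\[
\int h_\rho R_\rho^*\,dm+o(1)\longrightarrow-\int_ET\av{J\cdot W}\,dz.
\]
By \eqref{J} and \eqref{mhs}, $W=u'J+\xi B$ for a scalar function $\xi$. In particular $W$ is tangent to the tori, so the second equation in \eqref{mhs} holds on almost every torus separately. For almost every $z\in E$ it gives $\omega\cdot\partial_\theta\xi=0$, and $\xi$ is constant on the torus. Since $\av{J\cdot B}=0$, we get $\av{J\cdot W}=D_\infty u'$. This proves \eqref{law}.

{\em Step 4. Conclusion.} Compact subsets of admissible sets are admissible, and countably many admissible sets cover almost all of $\Gamma$. Hence $au'=j_{u-\varphi}$ almost everywhere. As $|j_{u-\varphi}|\leq CV$, \eqref{alow} shows that $u\in\mathcal D$, and \eqref{fub} gives \eqref{weak}.
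\end{proof}

From now on the law of $X_\rho(0)$ is fixed. We assume that it is concentrated on $\cO\times\R^3$ and has a density $\pi_0$ with respect to $m$. We put
\[
Y_\rho(t)=\Pi\big(x_\rho(t\wedge\tau_\rho)\big).
\]

\begin{Lemma}\label{tight}
As $\rho\to0$, the laws of $Y_\rho$ are tight in $C([0,\infty);\Gamma)$.
\end{Lemma}

\begin{proof}
Every interval of $\Gamma$ contains an admissible set of positive measure. Hence countably many functions $f_E$ separate the points of the compact space $\Gamma$. Stopping does not increase the modulus of continuity, so it is enough to prove that each process $f_E(x_\rho(\cdot))$ is tight on each interval $[0,t_0]$. By absolute continuity, we may assume that $X_\rho$ is stationary, with law proportional to $m$.

The magnetic force does not appear in It\^o's formula for $|v_\rho|^2$. Therefore the supremum of $|v_\rho|^4$ over a time interval of length $\rho^2$ has bounded expectation, and $\E\sup_{t\leq t_0}|v_\rho(t)|^4\leq C\rho^{-2}$. On the other hand,
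\[
|F_\rho-f|\leq C\rho\,|v|+C\rho^{7/4}(1+|v|^2).
\]
Thus $F_\rho(X_\rho)-f_E(x_\rho)\to0$ in probability, uniformly on $[0,t_0]$.

By Lemma \ref{poly},
\[
F_\rho(X_\rho(t))=F_\rho(X_\rho(0))+M_\rho(t)+\frac1\rho\int_0^tR_\rho(X_\rho(t'))\,dt'+o(1).
\]
The bracket of the martingale $M_\rho$ has density $2\rho^{-2}|\nabla_vF_\rho|^2\leq C(1+|v|^2)$.

For the integral we argue as in \cite{lz}. Since $\overline{R_\rho}=0$, the polynomial $\Theta=\rho N^{-1}R_\rho$ is well defined, and $(\cA_\rho+\cA_\rho^*)\Theta=-2\rho^{-1}R_\rho$. The reversed process has generator $\cA_\rho^*$. We apply It\^o's formula to $\Theta$ in both directions of time and add the results. This expresses $2\rho^{-1}\int_{t_1}^{t_2}R_\rho(X_\rho)\,dt$ as the sum of the increments of a forward and a backward martingale. Their brackets have density $2|\nabla_vN^{-1}R_\rho|^2\leq C(1+|v|^4)$.

By stationarity and the Burkholder-Davis-Gundy inequality, the increments of all three martingales have fourth moments at most $C(t_2-t_1)^2$. Kolmogorov's criterion now applies.
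\end{proof}

We can now prove the main result.

\begin{Theorem}\label{main}
Assume Hypotheses \ref{H1}, \ref{H2} and \ref{H3}, and let the initial condition of \eqref{lang} have a fixed absolutely continuous law on $\cO\times\R^3$. Then, as $\rho\to0$, the process $Y_\rho$ converges weakly in $C([0,\infty);\Gamma)$ to the diffusion $Y$ of Definition \ref{form}, started from the law of $\Pi(q_\rho(0))$, and $\tau_\rho$ converges in law to $\tau$.

If moreover $\pi_0\in L^2(m)$, the confinement time $\mathfrak t_\rho=\inf\{t:q_\rho(t)\notin\overline\cO\}$ satisfies
\begin{equation}\label{conf}
\lim_{\rho\to0}\nu\rho^2\,\E\,\mathfrak t_\rho=\E\,\mathfrak u(Y(0)),\qquad \mathfrak u(y)=\int_{[y,O_*]}\frac{V}{T\,D}\,dz.
\end{equation}
\end{Theorem}

\begin{proof}
Let $S_\rho(t)$ be the semigroup of $X_\rho$ killed at $\tau_\rho$, acting in $L^2(\cO\times\R^3,m)$. Let $S(t)$ be the semigroup of $\cE$, acting in the subspace $L^2(\Gamma,T\,dz)$. Both are strongly continuous contraction semigroups.

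We use the Trotter-Kurtz theorem \cite[Theorem 1.6.1]{ek}. Suppose that every $u$ in a core of the generator of $S$ is a limit of elements $u_\rho$ whose images under the generators of $S_\rho$ converge to the image of $u$. Then $S_\rho(t)\varphi\to S(t)\varphi$ for all $t\geq0$ and $\varphi\in L^2(\Gamma,T\,dz)$. The solutions of \eqref{weak} with $\varphi$ bounded form a core. By Lemma \ref{resolvent} they have the required property, since the images are $u_\rho-\varphi$ and $u-\varphi$.

Suppose first that $\pi_0\in L^2(m)$. If $t_1<\dots<t_l$ and $\varphi_1,\ldots,\varphi_l\in C(\Gamma)$ vanish at $O_*$, then
\[
\E\prod_{i=1}^l\varphi_i(Y_\rho(t_i))=\int\pi_0\,S_\rho(t_1)\big[\varphi_1S_\rho(t_2-t_1)[\varphi_2\cdots S_\rho(t_l-t_{l-1})\varphi_l]\big]\,dm.
\]
This converges to the same expression with $S$ in place of $S_\rho$. Adding constants to the $\varphi_i$, we obtain the convergence of all finite-dimensional distributions. Likewise,
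\[
\mathbb P(\tau_\rho>t)=\int\pi_0\,S_\rho(t)1\,dm\longrightarrow\mathbb P(\tau>t).
\]
A general density $\pi_0$ is handled by approximation in $L^1(m)$. Together with Lemma \ref{tight}, this proves the first part.

Let $\mathcal G_\rho=\int_0^\infty S_\rho(t)\,dt$. Letting $\lambda\to0$ in Lemma \ref{energy}, we see that $\mathcal G_\rho$ is bounded in $L^2(m)$, uniformly in $\rho$. Hence, for $\pi_0\in L^2(m)$,
\[
\E\,\tau_\rho^2=2\int\pi_0\,\mathcal G_\rho^21\,dm\leq C.
\]
It follows that $\nu\rho^2\,\E\,\mathfrak t_\rho=\E\,\tau_\rho\to\E\,\tau$. Finally, $y\mapsto\E_y\tau$ is the solution $\mathfrak u\in\mathcal D$ of $\cE(\mathfrak u,\phi)=\int_\Gamma\phi\,T\,dz$, $\phi\in\mathcal D$. By \eqref{fub} this means $a\mathfrak u'=-j_1$, which is the formula in \eqref{conf}.
\end{proof}

\begin{Remark}
\begin{enumerate}
\item The function $\mathfrak u$ is Lipschitz continuous and strictly monotone on each edge. At a resonance as in Remark \ref{regimes}(4) it satisfies $|\mathfrak u(z)-\mathfrak u(z_0)|\leq C|z-z_0|^3$. If such resonances are dense in an edge, $\mathfrak u$ is of class $C^1$ on no interval of that edge. Thus profiles that are flat at every resonance, as anticipated in \cite{grad,boo}, do arise from the particle dynamics.
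\item The order of the confinement time does not require all the tori to be present. Let $\widehat B$ be any smooth field such that $\widehat B-B$ is flat on one admissible set $E$ of positive measure. Lemma \ref{energy} uses no structure of the field, so $\E\,\tau_\rho\leq C$ also for $\widehat B$, when $\pi_0\in L^2(m)$. In Lemma \ref{poly} the change of field adds to $R_\rho$ the polynomial $(\nu\rho^2)^{-1}(v\times(\widehat B-B))\cdot\nabla_vF_\rho$. It has zero Gaussian average and its coefficients tend to zero. Hence $f_E(x_\rho)$ is still tight. For a particle starting inside all the tori of $E$, it follows that
\[
\lim_{t\to0}\,\limsup_{\rho\to0}\,\mathbb P(\nu\rho^2\,\mathfrak t_\rho\leq t)=0,
\]
whatever islands or chaotic layers $\widehat B$ has between these tori.
\end{enumerate}
\end{Remark}

\end{document}
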